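\documentclass[a4paper,10pt,parskip=half]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ue}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cN}{\mathcal N}
\newcommand{\Bf}{\mathcal B_{\mathrm f}}
\newcommand{\Bm}{\mathcal B_{\mathrm m}}
\newcommand{\Linf}{{L^\infty(\Omega)}}

\begin{document}
\setkomafont{title}{\normalfont\Large}
\title{The two blow-up laws of the radial two-dimensional Keller--Segel system with a logistic source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We classify the finite-time singularities of nonnegative radial solutions to the Neumann problem for
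\[
 u_t=\Delta u-\nabla\cdot(u\nabla v)+\kappa(|x|)u-\mu(|x|)u^p,\qquad 0=\Delta v-\bar v+u
\]
in a disk. Here $\bar v$ is either $v$ or the spatial mean of $u$, $\mu(r)\sim\mu_1r^\alpha$ near $r=0$, and $q:=p-\frac\alpha2\in(1,2)$. This includes constant $\mu>0$ with any $p\in(1,2)$.\\[5pt]
Every solution blowing up at a time $T$ concentrates a stationary state of mass $8\pi$, and exactly one of the laws
\[
 \|u(\cdot,t)\|_{L^\infty}\sim 2\ue^{2+\gamma}\,\frac{\ue^{\sqrt{2|\ln(T-t)|}}}{T-t}
 \qquad\text{and}\qquad
 \|u(\cdot,t)\|_{L^\infty}\sim C_*\,\frac{|\ln(T-t)|^{1/q}}{(T-t)^{2/q}}
\]
holds, with Euler's constant $\gamma$ and an explicit $C_*=C_*(p,\alpha,\mu_1)$. The first is the law of the undamped system. The second is created by the damping.\\[5pt]
Both laws occur at every initial mass above $8\pi$, and the first is stable. If $\kappa\le0$ and $\mu>0$ away from the origin, then all initial data on the boundary of the region of global existence blow up in finite time, according to the second law.\\[5pt]
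\textbf{AMS Classification (2020):} 35B44 (primary); 35B40, 35B51, 92C17 (secondary)
\end{abstract}

\section{Introduction}
Cells that follow the gradient of a substance they secrete tend to gather in small regions. These are the very regions in which overcrowding raises mortality, to a degree that may vary across the habitat. The competition between the two effects is modelled by
\begin{equation}\label{P}\tag{P}
\begin{cases}
 u_t=\Delta u-\nabla\cdot(u\nabla v)+\kappa(|x|)u-\mu(|x|)u^p&\text{in }\Omega\times(0,T),\\
 0=\Delta v-\bar v+u&\text{in }\Omega\times(0,T),\\
 \partial_\nu u=\partial_\nu v=0&\text{on }\partial\Omega\times(0,T),\\
 u(\cdot,0)=u_0&\text{in }\Omega .
\end{cases}
\end{equation}
We take $\Omega=B_R(0)\subset\R^2$ and treat both usual forms of the second equation: either $\bar v=v$ or, as in \cite{JL}, $\bar v=m(t)/|\Omega|$ with $m(t):=\int_\Omega u(\cdot,t)$.

For $\kappa=\mu=0$, radial blow-up is well understood. It leads to a Dirac mass \cite{SS}, which forms by the shrinking of a stationary state $8\Lambda(\Lambda+|x|^2)^{-2}$ of mass $8\pi$. Such solutions were constructed by Herrero and Vel\'azquez \cite{HV} and by Rapha\"el and Schweyer \cite{RS}. Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} obtained the precise law \eqref{free} below for $\Lambda$. They also found further rates, but only for sign-changing solutions. Mizoguchi \cite{Miz} proved that nonnegative radial solutions in $\R^2$ have just one blow-up rate; see also Buseghin and Collot \cite{BC}. Blow-up and global existence are separated by the mass $8\pi$, and at this threshold solutions are global \cite{BCM,BC}.

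In the presence of a logistic source, research has concentrated on whether blow-up occurs at all. In planar domains it is prevented by constant $\mu>0$ and $p\ge2$ \cite{TW}, and even by certain logarithmically weaker terms \cite{Xiang}. In higher dimensions it was detected in \cite{W11,W18,F21,BFL}, and Liu, Wang and Zhou \cite{LWZ} constructed blow-up in $\R^3$ for the optimal range of quadratic damping. In the disk, Fuest \cite{F20} proved blow-up at every mass above $8\pi$ for monotone coefficients with $\mu(r)\le\mu_1r^{2p-2}$, and global existence if $\mu(r)\ge\mu_1r^\alpha$ with $\alpha<p-2$.

These results do not say which singularities a damped system can form, or what separates blow-up from global existence once mass is no longer conserved. The classification in \cite{Miz} rests on comparison arguments, which do not carry over because the source makes the equation for the accumulated mass nonlocal.

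\textbf{Main results.}
Throughout, $\kappa$ and $\mu\ge0$ are H\"older continuous on $[0,R]$, and
\begin{equation}\label{H}
 \lim_{r\searrow0}\frac{\mu(r)}{r^\alpha}=\mu_1>0\quad\text{for some }\alpha\ge0,\qquad q:=p-\frac\alpha2\in(1,2).
\end{equation}
The blow-up result of \cite{F20} corresponds to $q\le1$. Under \eqref{H}, in contrast, the rate at which mass is lost diverges as a singularity forms. Let $X$ be the set of nonnegative radial functions in $C^0(\overline\Omega)$, with the uniform topology, and let $T=T(u_0)$ be the maximal existence time. We write $f\sim g$ if $f/g\to1$, denote Euler's constant by $\gamma$, and put
\[
 c_*:=\frac{\mu_1}2\int_0^\infty\frac{8^p\,\zeta^{\alpha/2}}{(1+\zeta)^{2p}}\dd\zeta .
\]

\begin{theorem}\label{th:class}
Let $u_0\in X$ with $T<\infty$. As $t\nearrow T$, we have $u(\cdot,t)\rightharpoonup8\pi\delta_0+u_T$ in the sense of measures for some $u_T\in L^1(\Omega)$, and
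\begin{equation}\label{profile}
 \sup_{x\in\Omega}\Big|\Lambda(t)\,u(x,t)-\frac8{(1+|x|^2/\Lambda(t))^2}\Big|\to0,
\end{equation}
where the function $\Lambda$ obeys exactly one of the following laws:
\begin{align}
 \Lambda(t)&\sim4\ue^{-2-\gamma}\,(T-t)\,\ue^{-\sqrt{2|\ln(T-t)|}}&&\text{(free collapse)},\label{free}\\
 \Lambda(t)^q&\sim\frac{q^3c_*}{2(2-q)^2}\cdot\frac{(T-t)^2}{|\ln(T-t)|}&&\text{(marginal collapse)}.\label{marg}
\end{align}
\end{theorem}

\begin{remark}
For constant $\mu>0$ and $p\in(1,2)$, marginal collapse means
\[
 \|u(\cdot,t)\|_\Linf^p\sim\frac{4(2p-1)(2-p)^2}{\mu p^3}\cdot\frac{|\ln(T-t)|}{(T-t)^2}.
\]
Thus damping produces a singularity whose rate exceeds the undamped one by a power of $T-t$. To our knowledge this law has not appeared before. Quadratic damping is covered as well, for instance with $\mu(r)=r^\alpha$ and $\alpha\in(0,2)$.
\end{remark}

Accordingly, $X$ is the disjoint union of $\mathcal G:=\{T=\infty\}$ and the sets $\Bf$ and $\Bm$ of data leading to free and to marginal collapse. Neither alternative is void.

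\begin{theorem}\label{th:exist}
The set $\Bf$ is open, and $T$ is continuous at each of its points. For every $m_0>8\pi$, both $\Bf$ and $\Bm$ contain functions with $\int_\Omega u_0=m_0$.
\end{theorem}

Without proliferation, marginal collapse takes over the role of the critical mass.

\begin{prop}\label{prop:threshold}
Suppose also that $\kappa\le0$, and that $\mu>0$ in $(0,R]$. Then $\mathcal G$ is open and contains all data of mass at most $8\pi$. The set $\Bm$ is closed and contains $\partial\mathcal G\cup\partial\Bf$. In particular, every continuous path in $X$ from $\mathcal G$ to $\Bf$ meets $\Bm$.
\end{prop}

We make no assertion about nonradial solutions or the range $q\le1$, and we do not claim that $\Bm$ is a hypersurface.

\textbf{Plan of the paper.}
In Section~\ref{sec:pre} we integrate the mass function of J\"ager and Luckhaus \cite{JL} once more. The result $J$ is concave in $s=|x|^2$. It solves the planar heat equation with a sink at the origin and a source $sL(t)$, where $2\pi L$ is the rate at which the damping removes mass. Heuristically, outside the collapsing core,
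\[
 J\approx h(t)+\frac s4h'(t),\qquad h\approx4\Lambda\ln\frac{T-t}\Lambda,\qquad h''\approx4L\approx4c_*\Lambda^{1-q}.
\]
So $h$ moves like a particle repelled from $0$, by a potential barrier which has finite height because $q<2$. The particle may turn back, reach $0$ with positive speed, or reach $0$ with zero speed. The last two cases are \eqref{free} and \eqref{marg}.

Section~\ref{sec:class} makes this rigorous. The core is controlled by slowly moving stationary states, a type of barrier familiar from \cite{KS}. The equation for $h$ is derived by compactness in Lemma~\ref{lm:red}. The two cases are told apart by a weighted supremum $\Theta$ of the negative part of $J$. We rescale at the record times of $\Theta$, adapting the classical method of \cite{Giga}, and show that a high record is always followed by a higher one. The constant in \eqref{free} is then found by projecting onto the first two eigenmodes in the parabolic region, as in \cite{HV,CGMN}. Section~\ref{sec:notes} contains the proofs of Theorem~\ref{th:exist} and Proposition~\ref{prop:threshold}.

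\section{Preliminaries}\label{sec:pre}
We start with the local theory, which follows from the usual contraction argument (cf.\ \cite{CW,TW} and \cite[Lemma~2.1]{F20}).

\begin{lemma}\label{lm:loc}
For each $u_0\in X$ there are $T\in(0,\infty]$ and a classical solution of \eqref{P} with a unique, nonnegative and radial first component $u\in C^0(\overline\Omega\times[0,T))\cap C^{2,1}(\overline\Omega\times(0,T))$, which is unbounded if $T<\infty$. If $u_{0n}\to u_0$ in $X$ and $t_1<T$, then $T(u_{0n})>t_1$ for large $n$, and $u_n\to u$ uniformly on $\overline\Omega\times[0,t_1]$.
\end{lemma}

Let $\kappa_1:=\max|\kappa|$. Since $\bar v\ge0$, we have $u_t\le\Delta u-\nabla v\cdot\nabla u+u^2+\kappa_1u$. Hence for some $c>0$,
\begin{equation}\label{short}
 \|u(\cdot,t)\|_\Linf\le2\|u_0\|_\Linf\qquad\text{for }t\le c/(1+\|u_0\|_\Linf).
\end{equation}

We need estimates that are uniform over families of solutions. We therefore fix $M>1$ and, from now on, only consider data with
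\begin{equation}\label{adm}
 \int_\Omega u_0\le M\quad\text{and}\quad|x|^2u_0(x)\le M,\qquad\text{and times }t\le M.
\end{equation}
Any given solution with $T<\infty$ fits into this setting for large $M$. Positive constants $c,C$ may depend on $M$ and on the coefficients of \eqref{P}. In particular $m(t)\le M\ure^{\kappa_1M}\le C$.

For $s\in[0,R^2]$ we set $U(s,t):=u(\sqrt s,t)$ and
\[
 w(s,t):=\frac12\int_0^sU(s',t)\dd s',\qquad J(s,t):=\int_0^s(4-w(s',t))\dd s',\qquad L(t):=\frac1{2\pi}\int_\Omega\mu u^p .
\]
Thus $2\pi w(s,t)$ is the mass in $B_{\sqrt s}(0)$. The function $J(\cdot,t)$ is concave, with $J(0,t)=0$, $-C\le J_s\le4$ and $J_{ss}=-U/2$. We shall often use that $J/s$ is nonincreasing in $s$.

\begin{lemma}\label{lm:eq}
With $\cN[\psi]:=4s\psi_{ss}+4\psi_s-\psi_s^2$, we have
\begin{equation}\label{weq}
 w_t\le4sw_{ss}+(w^2)_s+C\qquad\text{and}\qquad J_t=\cN[J]+F,
\end{equation}
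where
\begin{equation}\label{Fbd}
 F\ge-\kappa_1(4s-J)\ge-Cs\qquad\text{and}\qquad|F-sL(t)|\le Cs^{2-q}.
\end{equation}
Moreover,
\begin{equation}\label{Ubd}
 U(s,t)\le\frac Cs,\qquad\text{and}\qquad U(s,t)\le\frac Cs\sup_{t'\in[t-s,t]}w(2s,t')\quad\text{if }s\le\min\{t,\tfrac{R^2}2\}.
\end{equation}
\end{lemma}
\begin{proof}
Let $g(s,t):=\frac1{2\pi}\int_{B_{\sqrt s}(0)}\bar v$. As $\bar v\ge0$ is bounded in every $L^k(\Omega)$ with $k<\infty$, we have $0\le g\le C\min\{s^{1/2},s^{2-q}\}$. The second equation gives $rv_r=g-w$, so $|\nabla v|\le C/|x|$.

Rescale the annulus $\{s/2<|x|^2<2s\}\cap\Omega$ to unit size. There $u$ is a nonnegative subsolution of $u_t=\nabla\cdot(\nabla u-u\nabla v)+\kappa_1u$ with bounded drift. The local $L^1$--$L^\infty$ estimate for such subsolutions \cite[Chapter~VI]{Lie} gives the second bound in \eqref{Ubd}. Together with its versions at the no-flux boundary and at $t=0$, and with \eqref{adm}, it also gives the first.

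Integrating the first equation of \eqref{P} over $B_{\sqrt s}(0)$ yields
\[
 w_t=4sw_{ss}+2(w-g)w_s+\frac12\int_0^s(\kappa U-\mu U^p)\dd s',
\]
with $\kappa,\mu$ evaluated at $\sqrt{s'}$. This implies the inequality for $w$. Since $\int_0^s(4s'w_{ss}+2ww_s)=4sw_s-4w+w^2$, a second integration gives the equation for $J$, with
\[
 F=\int_0^sgU\dd s'+\frac12\int_0^s(s-s')(\mu U^p-\kappa U)\dd s'.
\]
The lower bound follows from $\frac12\int_0^s(s-s')U\dd s'=4s-J$. The terms containing $g$ and $\kappa$ are $O(s^{2-q})$. Finally, $\mu U^p\le Cs^{-q}$ by \eqref{Ubd}, so
\[
 0\le sL-\frac12\int_0^s(s-s')\mu U^p\dd s'=\frac12\int_0^{R^2}\min\{s,s'\}\,\mu U^p\dd s'\le Cs^{2-q}.\qedhere
\]
\end{proof}

We record three consequences. For some $s_0>0$,
\begin{equation}\label{basic}
 |J_t-sL|\le C,\qquad\int_0^tL\le C,\qquad w(s,t)^p\le Cs^{q-1}L(t)\quad\text{for }s\le s_0.
\end{equation}
The first follows from Lemma~\ref{lm:eq} and the second from $m'\le\kappa_1m-2\pi L$. The third is H\"older's inequality, as $\int_0^s\mu(\sqrt{s'})^{-1/(p-1)}\dd s'\le Cs^{(q-1)/(p-1)}$ for small $s$. In particular $J_t\ge-C$. Hence, if $T\le M$, then $J(\cdot,t)$ converges uniformly as $t\nearrow T$ to a concave function $J(\cdot,T)$.

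In all comparison arguments below, $F$ is treated as a given function or replaced by a bound from \eqref{Fbd}. If $\psi$ and $J$ satisfy opposite differential inequalities and are ordered on the parabolic boundary of a rectangle, then they are ordered inside. To see this, perturb $\psi$ by $\pm\eta\ure^{(\kappa_1+1)t}$ and consider a first contact point, where $\psi_s=J_s$. The degeneracy at $s=0$ is harmless, since the ordering there is part of the assumption.

\section{Every singularity obeys one of two laws}\label{sec:class}

\subsection{Barriers for the core}
For $\Lambda>0$ let
\[
 \Phi_\Lambda(s):=4\Lambda\ln\Big(1+\frac s\Lambda\Big),\qquad\phi_\Lambda(s):=\frac{s^2}{s+\Lambda},\qquad k:=\frac s{s+\Lambda}.
\]
The function $\Phi_\Lambda$ is the transform $J$ of the stationary state $8\Lambda(\Lambda+s)^{-2}$. Direct computations give, for $|\sigma|\le\frac12$,
\begin{align}
 \cN[\Phi_\Lambda+\sigma\phi_\Lambda]&=\sigma k^2\big(4-\sigma(2-k)^2\big),\label{b1}\\
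 0\le\partial_\Lambda(\Phi_\Lambda+\sigma\phi_\Lambda)&=4\sum_{i\ge2}\frac{k^i}i-\sigma k^2\le4k^2\Big(1+\ln\Big(1+\frac s\Lambda\Big)\Big),\label{b2}\\
 2\phi_\Lambda\le4s-\Phi_\Lambda&\le\min\Big\{4\phi_\Lambda,\frac{2s^2}\Lambda\Big\}.\label{b3}
\end{align}
The next two lemmata show that the values of $J$ at a single radius determine the size of the core, after a waiting time that does not depend on the earlier state of the core.

\begin{lemma}\label{lm:low}
Let $0<\Lambda\le Z\le R^2$ and $\sigma\in(0,\frac12]$ with $\sigma\ge8\kappa_1Z$. Suppose that $J(Z,t)\ge\Phi_\Lambda(Z)+\sigma Z$ for $t\in[t_0,t_1)$. Then for $t_0+5\Phi_\Lambda(Z)/\sigma\le t<t_1$,
\[
 J\ge\Phi_\Lambda\ \text{ in }[0,Z],\qquad U\le\frac C{s+\Lambda}\ \text{ in }[0,R^2],\qquad L\le C\Lambda^{1-q}.
\]
\end{lemma}
\begin{proof}
At time $t_0$ we have $J\ge4s-Ks^2$ for some $K>0$ depending on $u(\cdot,t_0)$. By concavity also $J\ge(\sigma+\Phi_\Lambda(Z)/Z)s$ in $[0,Z]$. We use the first bound and \eqref{b3} for $s\le\frac1{2K}$, and the second bound for larger $s$. This shows that $J(\cdot,t_0)\ge\Phi_{\lambda_0}+\sigma\phi_{\lambda_0}$ in $[0,Z]$ if $\lambda_0\in(0,\Lambda)$ is small enough.

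Let $\lambda(t_0)=\lambda_0$ and $4\lambda'(1+\ln(1+Z/\lambda))=\sigma$ until $\lambda$ reaches $\Lambda$, and keep $\lambda$ constant afterwards. The first phase lasts at most
\[
 \frac4\sigma\int_0^\Lambda\Big(1+\ln\Big(1+\frac Z\lambda\Big)\Big)\dd\lambda\le\frac{4\Lambda}\sigma\Big(2+\ln\Big(1+\frac Z\Lambda\Big)\Big)\le\frac{4\Phi_\Lambda(Z)}\sigma .
\]
For $\psi:=\Phi_{\lambda(t)}+\sigma\phi_{\lambda(t)}$, the relations \eqref{b1}--\eqref{b3} give $\psi_t\le\sigma k^2$, $\cN[\psi]\ge2\sigma k^2$ and $\kappa_1(4s-\psi)\le8\kappa_1Zk^2\le\sigma k^2$. So $\psi$ is a subsolution, and $J\ge\psi$. Thus $J\ge\Phi_\Lambda$ after the first phase.

For $s\le\Lambda/4$, the monotonicity of $w$ and \eqref{b3} now give $w(2s,t)\le(16s-J(4s,t))/(2s)\le16s/\Lambda$. After a further time $\Lambda\le\Phi_\Lambda(Z)/\sigma$, the bound for $U$ follows from \eqref{Ubd}. It implies the bound for $L$ because $q>1$.
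\end{proof}

\begin{lemma}\label{lm:up}
Let $Z\in(0,R^2]$, $0<\Lambda\le\Lambda_0$, $\sigma\in(0,\frac12]$ and $H>0$ satisfy $H+\sigma Z\le\Phi_\Lambda(Z)$. Suppose that $J\le H$ in $[0,Z]\times[t_0,t_1)$. Then
\[
 J(s,t)\le\Phi_\Lambda(s)+\frac{H^2}{\Lambda_0}+\int_{t_0}^t\big(ZL+CZ^{2-q}\big)
\]
for $s\le Z$ and $t_0+\frac{\Lambda_0}\sigma(1+\ln(1+\frac Z\Lambda))\le t<t_1$.
\end{lemma}
\begin{proof}
Let $\lambda$ decrease from $\lambda(t_0)=\Lambda_0$ with speed $\sigma/(1+\ln(1+Z/\Lambda))$ until it reaches $\Lambda$, and keep it constant afterwards. By \eqref{b1}, \eqref{b2} and \eqref{Fbd},
\[
 \psi:=\Phi_{\lambda(t)}-\sigma\phi_{\lambda(t)}+\frac{H^2}{\Lambda_0}+\int_{t_0}^t\big(ZL+CZ^{2-q}\big)
\]
satisfies $\psi_t\ge\cN[\psi]+F$. Also $\psi(0,t)>0$ and $\psi(Z,t)\ge H$. At time $t_0$, \eqref{b3} gives $\psi\ge4s-3s^2/\Lambda_0+H^2/\Lambda_0\ge4s\ge J$ in $[0,H/4]$. As $\psi$ is concave, also $\psi\ge H\ge J$ in $[H/4,Z]$. Hence $J\le\psi$.
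\end{proof}

\subsection{The collapsing mass}
\begin{lemma}\label{lm:mass}
If $T\le M$, then $J(\cdot,T)\le0$ and $J(s,T)/s\to0$ as $s\searrow0$. Moreover, $u(\cdot,t)\rightharpoonup8\pi\delta_0+u_T$ for some $u_T\in L^1(\Omega)$.
\end{lemma}
\begin{proof}
By concavity, $w(s,t)\to w(s,T):=4-J_s(s,T)$ for all but countably many $s$. Let $\mathfrak m:=\lim_{s\searrow0}w(s,T)$. In view of \eqref{Ubd}, all assertions follow once we show $\mathfrak m=4$.

If $\mathfrak m<4$, there are $\sigma\in(0,\frac12]$ and $Z$ with $8\kappa_1Z\le\sigma$ and $J(Z,t)\ge2\sigma Z$ for $t$ near $T$. Lemma~\ref{lm:low}, with $\Lambda$ small, then shows that $u$ is bounded. So $\mathfrak m\ge4$.

Let $Z_n\to0$ and $w_n(y,t):=w(Z_ny,T+Z_nt)$. As $w$ is monotone in $s$, there are $0\le\eta_n\to0$ with $f_n:=\mathfrak m+\eta_n-w_n\ge0$ in $[0,3]\times[-2,0)$. For $0<a<b<3$, the function $\chi:=(y-a)_+^3(b-y)_+^3$ satisfies $(4y\chi)''-C|\chi'|\ge-C_{a,b}\chi$. Therefore \eqref{weq} gives
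\[
 \frac{\mathrm d}{\mathrm dt}\int\chi f_n\ge\int\big((4y\chi)''-C|\chi'|\big)f_n-CZ_n\ge-C_{a,b}\int\chi f_n-CZ_n .
\]
Since $\lim_{t\nearrow0}\int\chi f_n\le\eta_n\int\chi$, Gr\"onwall's lemma shows that $w_n(\cdot,t)\to\mathfrak m$ in $L^1((0,3))$, uniformly for $t\in[-2,0)$. Thus $J(Z_ny,T+Z_nt)/Z_n\to(4-\mathfrak m)y$.

Now test the rescaled equation for $J$ with $\chi$ and integrate over $t\in(-2,-1)$. The contribution of $F$ is at most $C\int_{T-2Z_n}^TL+CZ_n^{2-q}$, which tends to $0$. In the limit we obtain $\mathfrak m(4-\mathfrak m)=0$.
\end{proof}

\subsection{The reduced equation}
We set $\theta:=\frac2q-1\in(0,1)$ and
\[
 \omega(s):=s^\theta\Big(\frac1\theta+\ln\frac{R^2}s\Big)^{1-\frac1q},\qquad
 \Theta(t):=\sup_{0<s\le R^2}\frac{\max\{-J(s,t),0\}}{s\,\omega(s)}.
\]
The weight satisfies $\frac\theta q\le\frac{s\omega'}\omega\le\theta$ and $s^2|\omega''|\le C\omega$. Hence
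\begin{equation}\label{om}
 y^{\theta/q}\le\frac{\omega(Zy)}{\omega(Z)}\le y^\theta\quad\text{for }y\ge1,\qquad\text{and}\qquad\lim_{Z\searrow0}\frac{\omega(Zy)}{\omega(Z)}=y^\theta\quad\text{for }y>0.
\end{equation}
While $u$ is bounded, $J$ is positive for small $s>0$. Therefore $\Theta$ is continuous in $t<T$ and in $u_0$, and the supremum is attained whenever it is positive.

Consider a sequence of solutions, with transforms $J_n,U_n$, functions $\Theta_n$ and existence times $T_n$. Let $t_n\le\min\{T_n,M\}$, $Z_n\to0$ and $A_n\ge1$, where either $A_n\equiv1$ or $A_n\to\infty$. Assume that for some $K>0$,
\begin{equation}\label{hyp}
 \frac{t_n}{Z_n}\to\infty,\qquad\eps_n:=A_n\omega(Z_n)\to0,\qquad\Theta_n\le KA_n\ \text{ in }[0,t_n),\qquad J_n(Z_n,t_n)\le0 .
\end{equation}
Put $\ell_n:=\ln\frac1{\eps_n}$ and, for $t<0$,
\[
 j_n(y,t):=\frac{J_n(Z_ny,t_n+Z_nt)}{\eps_nZ_n},\qquad L_n(t):=\frac{Z_n}{\eps_n}L(t_n+Z_nt),
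\]
where $L$ belongs to the $n$-th solution. Finally, let $\nu:=c_*(4\theta)^{q-1}$ if $A_n\equiv1$, and $\nu:=0$ if $A_n\to\infty$.

\begin{lemma}\label{lm:red}
Along a subsequence, there is a continuous convex function $h\colon(-\infty,0]\to[0,\infty)$, with left derivative $h'$, such that the following holds.
\begin{enumerate}
\item[(a)] $j_n(y,t)\to h(t)+\frac y4h'(t)$ for all $y>0$ and a.e.\ $t<0$. If $0>\bar t_n\to\bar t$, then $\liminf j_n(y,\bar t_n)\ge h(\bar t)+\frac y4h'(\bar t)$.
\item[(b)] Let $h>0$ on a compact interval $I\subset(-\infty,0]$. Then $h''=4\nu h^{1-q}$ in $I$, and the convergence in (a) is uniform for $t\in I\setminus\{0\}$ and locally uniform in $y>0$. Let $\Lambda_n:=\eps_nZ_nh(t)/(4\ell_n)$. At the times $t_n+Z_nt$ with $t\in I\setminus\{0\}$, we have uniformly
\[
 \sup_\zeta\Big|\Lambda_nU_n(\Lambda_n\zeta)-\frac8{(1+\zeta)^2}\Big|\to0,\qquad L\sim c_*\Lambda_n^{1-q},
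\]
as well as $J_n(s)\le C\Lambda_n\ln(\ue+s/\Lambda_n)$ for $s\le Z_n$.
\item[(c)] If $A_n\equiv1$, then $h$ does not vanish identically on any open interval.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\eps_n\ge\omega(Z_n)$ and $\theta<2-q$, we have
\begin{equation}\label{small}
 Z_n^{2-q}\ell_n/\eps_n\to0 .
\end{equation}
Therefore, locally uniformly in $y$,
\begin{equation}\label{jeq}
 \partial_tj_n=4y\,\partial_y^2j_n+4\partial_yj_n-\eps_n(\partial_yj_n)^2+yL_n+o(1),\qquad\eps_n|\partial_yj_n|\le C.
\end{equation}

\emph{Step 1: bounds.} Fix $Y\ge1$. By \eqref{hyp} and \eqref{om}, the concave function $f:=j_n(Y\cdot,t)+25KY^{1+\theta}$ is nonnegative on $[0,5]$. Choose $0\le\chi\in C_c^\infty((2,3))$ with $\int\chi=1$, and let $G(t):=\int\chi f\dd y$. Concavity gives $\max f\le\frac52G$ and $|f_y|\le\frac52G$ on $[1,4]$. In particular $Y^{1+\theta}\le Cf(0)\le CG$.

Testing \eqref{jeq} and integrating by parts once, we obtain for large $n$
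\[
 G'\ge-\frac CYG+2YL_n\qquad\text{in }[-Y,0),
\]
with $C$ independent of $Y$. As $J_n(s,t_n)\le0$ for $s\ge Z_n$, we have $G(0^-)\le25KY^{1+\theta}$. Integrating backwards in time, we find for $n\ge n_0(Y)$ that
\begin{equation}\label{growth}
 |j_n|\le CY^{1+\theta}\ \text{ in }[0,5Y]\times[-Y,0),\qquad\int_{-Y}^0L_n\le CY^\theta .
\end{equation}
By concavity, $\partial_yj_n$ is then locally bounded for $y>0$. It is also bounded from below for $y\in[0,1]$ and bounded $t$.

\emph{Step 2: the outer limit.} Let $P_n(t):=\int_t^0L_n$ and $\tilde j_n:=j_n+yP_n$. By \eqref{jeq}, the functions $t\mapsto\int\varphi\tilde j_n\dd y$ are locally equi-Lipschitz for each $\varphi\in C_c^\infty((0,\infty))$. With the bound on $\partial_yj_n$, this makes $\tilde j_n$ equicontinuous on compact subsets of $(0,\infty)\times(-\infty,0]$. Along a subsequence, $\tilde j_n\to\tilde j$ uniformly on such sets, and $P_n\to P$ pointwise with $P$ nonincreasing.

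The limit satisfies $\tilde j_t=4y\tilde j_{yy}+4\tilde j_y-4P$. Hence $\tilde j(|x|^2,t)-4\int_t^0P$ solves the heat equation in $(\R^2\setminus\{0\})\times(-\infty,0)$. By \eqref{growth} it is bounded by $C(1+|x|^2+|t|)^{1+\theta}$. The singularity at $x=0$ is removable, as comparison with $\pm\eta\ln|x|$ shows. Since $\theta<1$, interior estimates on large cylinders show that all derivatives of parabolic order four vanish. Being radial, the function equals $a+b(|x|^2+4t)$ for some $a,b\in\R$.

Put $h(t):=a+4bt+4\int_t^0P$. Then $h$ is convex, $h'=4(b-P)$ almost everywhere, and $4L_n\rightharpoonup h''$ in $(-\infty,0)$. Moreover,
\begin{equation}\label{outer}
 j_n(y,t)=h(t)+y\,(b-P_n(t))+o(1)
\end{equation}
uniformly for bounded $t$ and locally uniformly in $y>0$. This proves (a); for its second part we use $P_n(\bar t_n)\le P_n(t')$ for $t'<\bar t$ and let $t'\nearrow\bar t$. The bound $\Theta_n\le KA_n$ gives $h+\frac y4h'\ge-Ky^{1+\theta}$ for all $y>0$, whence $h\ge0$.

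\emph{Step 3: the core.} Fix $t_0\le0$ and $\delta\in(0,1)$. Let $h_0:=h(t_0)$ and $\Lambda_n^\pm:=\eps_nZ_n(h_0\pm3\delta)/(4\ell_n)$. By \eqref{outer} and the lower bound on $\partial_yj_n$, there is $\eta_0>0$ such that for each $\eta\in(0,\eta_0)$ and all large $n$,
\[
 j_n(\eta,t)\ge h_0-\delta,\qquad\max_{y\le\eta}j_n(y,t)\le h_0+\delta\qquad\text{if }t<0,\ |t-t_0|\le2\eta_0 .
\]
We apply Lemma~\ref{lm:up} with
\[
 Z=Z_n\ell_n^{-4},\quad H=\eps_nZ_n(h_0+\delta),\quad\sigma=\delta\eps_n\ell_n^4,\quad\Lambda=\Lambda_n^+,\quad\Lambda_0=\eps_nZ_n\ell_n^2 .
\]
This is allowed because $\Phi_\Lambda(Z)\sim\eps_nZ_n(h_0+3\delta)$. The waiting time is $O(Z_n/\ell_n)$. By \eqref{growth} and \eqref{small}, the additive terms are $o(\eps_nZ_n/\ell_n)$. So at the times corresponding to $|t-t_0|\le\eta_0$,
\begin{equation}\label{sand1}
 J_n\le\Phi_{\Lambda_n^+}+o(\Lambda_n^+)\qquad\text{for }s\le Z_n\ell_n^{-4}.
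\end{equation}

If $h_0>3\delta$, we also apply Lemma~\ref{lm:low} with $Z=\eta Z_n$, $\sigma=\delta\eps_n/\eta$ and $\Lambda=\Lambda_n^-$. Here $\sigma\ge8\kappa_1Z$ for large $n$ by \eqref{small}. The waiting time is at most $5h_0\eta Z_n/\delta$, which is below $\eta_0Z_n/2$ for small $\eta$. At the times corresponding to $|t-t_0|\le\frac32\eta_0$ we thus have
\begin{equation}\label{sand2}
 J_n\ge\Phi_{\Lambda_n^-}\quad\text{for }s\le\eta Z_n,\qquad U_n\le\frac C{s+\Lambda_n^-}.
\end{equation}

\emph{Step 4: proof of (b) and (c).} Cover $I$ by finitely many of these time intervals and let $\delta\searrow0$. Then $J_n(\Lambda_n\zeta)/\Lambda_n\to\Phi_1(\zeta)$ locally uniformly in $\zeta$, and $\Lambda_nU_n(\Lambda_n\zeta)\le C/(1+\zeta)$.

After parabolic rescaling by $\Lambda_n$, the first equation in \eqref{P} has bounded drift, since $|v_r|\le(w+g)/r$. Its zeroth order coefficient is $O(\Lambda_n^{2-q})$. The rescaled densities are therefore locally equi-H\"older continuous. So they converge locally uniformly to $-2\Phi_1''=8(1+\zeta)^{-2}$, and the tail bound makes the convergence uniform.

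Dominated convergence now gives $L\sim c_*\Lambda_n^{1-q}$, that is,
\[
 L_n\sim c_*(4\ell_n)^{q-1}Z_n^{2-q}\eps_n^{-q}\,h^{1-q}\sim c_*A_n^{-q}\Big(\frac{4\ell_n}{|\ln Z_n|}\Big)^{q-1}h^{1-q}.
\]
Since $\ell_n\le\ln\frac1{\omega(Z_n)}\sim\theta|\ln Z_n|$, with equality if $A_n=1$, we get $L_n\to\nu h^{1-q}$ uniformly. This yields the equation for $h$ and, by \eqref{outer}, the uniform convergence of $j_n$. The last bound in (b) follows from \eqref{sand1} for $s\le Z_n\ell_n^{-4}$. For $Z_n\ell_n^{-4}\le s\le Z_n$ it follows from $J_n\le C\eps_nZ_n\le C\Lambda_n\ell_n$.

Finally, let $A_n\equiv1$ and suppose that $h=0$ near some $t_0<0$. Evaluating \eqref{sand1} at $s=\Lambda_n^+$ shows that $w_n(\Lambda_n^+)\ge4(1-\ln2)-o(1)\ge1$. By \eqref{basic}, $L_n\ge c>0$ near $t_0$. This contradicts $4L_n\rightharpoonup h''=0$.
\end{proof}

This already settles the case of bounded $\Theta$.

\begin{lemma}\label{lm:marg}
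If $T\le M$ and $\Theta$ is bounded in $[0,T)$, then \eqref{profile} and \eqref{marg} hold.
\end{lemma}
\begin{proof}
Let $Z_n\to0$ be arbitrary, and take $t_n=T$ and $A_n=1$. Then \eqref{hyp} holds by Lemma~\ref{lm:mass}. We must have $h(0)=0$, for otherwise $u$ would be bounded near $T$ by Lemma~\ref{lm:red}(b). Convexity and part (c) imply that $h>0$ and $h'<0$ in $(-\infty,0)$.

From $h(0)+\frac y4h'(0)\ge-Ky^{1+\theta}$ for all $y>0$, we infer $h'(0)=0$. Integrating $h''=4\nu h^{1-q}$ thus gives $\frac12h'^2=\frac{4\nu}{2-q}h^{2-q}$, and so
\[
 h(t)=K_0|t|^{2/q}\qquad\text{with }K_0^q=2q\nu/\theta .
\]
This limit does not depend on the sequence. Part (b) at $t=-1$ therefore yields \eqref{profile} with $\Lambda\sim K_0\tau\omega(\tau)/(4\theta|\ln\tau|)$, where $\tau=T-t$. Since $(K_0/4\theta)^q=qc_*/(2\theta^2)$, this is \eqref{marg}.
\end{proof}

\subsection{Records of $\Theta$}
We call $(Z,t,A)$ a \emph{record} if $A>0$, $\Theta\le A$ in $[0,t]$ and $J(Z,t)=-AZ\omega(Z)$. Its \emph{excess} is $\eps:=A\omega(Z)=-J(Z,t)/Z$. The record is \emph{$\delta$-good} if
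\[
 A\ge1/\delta,\qquad\eps\le\delta,\qquad Z\le\delta t,\qquad t+Z\le M.
\]
A \emph{successor} is a record $(Z',t',2^\theta A)$, where $t'$ is the first time at which $\Theta=2^\theta A$. We abbreviate $d_*:=\frac\theta{4(1+\theta)}<\frac18$.

\begin{lemma}\label{lm:step}
Let $(Z_n,t_n,A_n)$ be $\delta_n$-good records of a sequence of solutions, with $\delta_n\to0$. Then successors exist for large $n$, and they satisfy
\[
 \frac{Z_n'}{Z_n}\to\frac12,\qquad\frac{t_n'-t_n}{Z_n}\to\frac{d_*}2,\qquad\frac{\eps_n'}{\eps_n}\to1.
\]
Moreover, the conclusions of Lemma~\ref{lm:red}(b) hold at the times $t_n+Z_nt\in[t_n,t_n']$, with $h(t)=4(1+\theta)(d_*-t)$.
\end{lemma}
\begin{proof}
Note that $Z_n\to0$, as $\omega(Z_n)\le\delta_n^2$. For the moment, let $t_n'>t_n$ be the largest time not exceeding $\min\{T_n,t_n+\frac34d_*Z_n\}$ such that $\Theta_n<2^\theta A_n$ and $J_n(Z_n,\cdot)<0$ in $[t_n,t_n')$. Lemma~\ref{lm:red} applies with end times $t_n'$ and $\nu=0$. Along a subsequence, $(t_n'-t_n)/Z_n\to d\in[0,\frac34d_*]$. We shift the rescaled time so that $t_n$ corresponds to $0$. Then $h$ is defined on $(-\infty,d]$.

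Since $\Theta_n\le A_n$ before $t_n$, we have $h(0)+\frac y4h'(0)\ge-y^{1+\theta}$ for all $y>0$. By $j_n(1,0)=-1$ and Lemma~\ref{lm:red}(a), equality holds at $y=1$. Hence $h(0)=\theta$ and $h'(0)=-4(1+\theta)$. As $h$ is affine wherever it is positive,
\[
 h(t)=4(1+\theta)(d_*-t)\ge\theta/4\qquad\text{for all }t\le d.
\]
By Lemma~\ref{lm:red}(b), the solutions are bounded up to $t_n'$, so $t_n'<T_n$. Furthermore, with $\xi:=1-d/d_*\in[\frac14,1]$,
\begin{equation}\label{endlim}
 \frac{-J_n(Z_ny,t_n')}{A_nZ_ny\,\omega(Z_ny)}\to\frac{(1+\theta)y-\theta\xi}{y^{1+\theta}}\qquad\text{locally uniformly in }y>0.
\end{equation}
The right-hand side is positive at $y=1$. It attains its maximum $\xi^{-\theta}$ only at $y=\xi$. It is negative at $y=\theta/10$, so by concavity smaller $y$ do not contribute to $\Theta_n(t_n')$.

To handle large $y$, let $\psi:=-A_n\omega(s)(s+C_1(t-t_n))$ in $[YZ_n,R^2]\times[t_n,t_n']$, where $Y\ge C_1$. Then $s|\psi_{ss}|+|\psi_s|\le CA_n\omega$ with $C$ independent of $C_1$. On the other hand $J_t\ge4sJ_{ss}-C|J_s|-Cs$. Thus $\psi$ is a subsolution if $C_1$ is fixed large. We have $\psi\le J_n$ at $t=t_n$, and at $s=R^2$ because $A_n\to\infty$. For large $Y$ this also holds at $s=YZ_n$, since $j_n(Y,t)\ge-2Y$ for large $n$. Consequently,
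\[
 \frac{-J_n(s,t_n')}{A_ns\,\omega(s)}\le1+\frac{C_1}Y<2^\theta\qquad\text{for }s\ge YZ_n,
\]
once $Y$ is large enough.

Now \eqref{endlim} and $\Theta_n(t_n')\le2^\theta A_n$ give $\xi\ge\frac12$. So the cap $\frac34d_*$ is not reached, and $J_n(Z_n,t_n')<0$. The only remaining possibility is $\Theta_n(t_n')=2^\theta A_n$. By \eqref{endlim} this forces $\xi=\frac12$ and $Z_n'/Z_n\to\frac12$. Then $\eps_n'/\eps_n\to1$ by \eqref{om}. All limits are independent of the subsequence.
\end{proof}

\begin{lemma}\label{lm:trap}
There is $\delta_0=\delta_0(M)>0$ with the following property. If a solution has a $\delta_0$-good record $(Z_0,t_0,A_0)$, then $T\le t_0+Z_0$, and this record starts an infinite sequence of successors $(Z_k,t_k,A_k)$. In particular, $\Theta$ is unbounded.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:step} and a contradiction argument, there is $\delta_1>0$ such that every $\delta_1$-good record has a successor with $Z'\le\frac34Z$ and $t'+Z'\le t+Z$. The successor is again $\delta_1$-good provided that $\eps'\le\delta_1$.

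Let $S:=Z_0\eps_0^{-1/2}$, which is at most $R^2$ if $\delta_0$ is small. For any record obtained in this way from the initial one, the monotonicity of $J/s$, the bound $J_t\ge-C$ and \eqref{om} give
\[
 \eps_k\le-\frac{J(S,t_k)}S\le-\frac{J(S,t_0)}S+\frac{CZ_0}S\le\eps_0\Big(\frac S{Z_0}\Big)^\theta+C\eps_0^{1/2}\le C\delta_0^{1/2}.
\]
For small $\delta_0$ the iteration therefore never stops. As $A_k\to\infty$ and $t_k\le t_0+Z_0$, the claim follows.
\end{proof}

\subsection{The law of free collapse}
\begin{lemma}\label{lm:free}
If $T\le M-1$ and $\Theta$ is unbounded in $[0,T)$, then \eqref{profile} and \eqref{free} hold.
\end{lemma}
\begin{proof}
We write $\tau:=T-t$.

\emph{Step 1: first order behaviour.} Records exist at all large levels $A$. As $A\to\infty$, their times tend to $T$, and $Z\to0$ because $A\omega(Z)\le C$. Their excess is eventually at most $-J(S,t)/S$ for each fixed $S$, so it tends to $0$ by Lemma~\ref{lm:mass}.

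Lemmata~\ref{lm:trap} and~\ref{lm:step} thus provide records with $Z_{k+1}/Z_k\to\frac12$, $\eps_{k+1}/\eps_k\to1$ and $T-t_k\sim d_*Z_k$. For $t\in[t_k,t_{k+1})$ we put
\[
 \bar\eps(t):=(1+\theta)\eps_k,\qquad\Lambda(t):=\frac{\bar\eps\tau}{|\ln\bar\eps|}.
\]
By Lemma~\ref{lm:step}, \eqref{profile} holds with this $\Lambda$. Both $\bar\eps$ and $\Lambda/\tau$ are slowly varying in $\tau$. In particular, for each $\eta>0$ they change by at most a factor $C_\eta z^\eta$ when $\tau$ is multiplied by $z\ge1$. As $L\sim c_*\Lambda^{1-q}$ and $q<2$, it follows that near $T$
\begin{equation}\label{negl}
 \tau(1+L)+\tau^{2-q}\le\bar\eps^2 .
\end{equation}
From Lemma~\ref{lm:step}, the bound $\Theta\le A_{k+1}$ and concavity we further obtain
\begin{gather}
 \frac{J(\tau y,t)}{\bar\eps\tau}\to4-y\ \ (y>0),\qquad|J(\tau y,t)|\le C\bar\eps\tau(1+y)^2,\qquad|J_s(\tau y,t)|\le C\bar\eps y\ \ \big(1\le y\le\tfrac{R^2}{2\tau}\big),\label{f1}\\
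 J_s(\Lambda\zeta,t)\to\frac4{1+\zeta},\qquad|J_s(\Lambda\zeta,t)|\le C\,\frac{\ln(\ue+\zeta)}{1+\zeta}\quad\big(\zeta\le\tfrac\tau\Lambda\big).\label{f2}
\end{gather}
For the last bound we used $-C\bar\eps\le J_s\le\min\{4,J/s\}$ for $s\le\tau$. By dominated convergence,
\begin{equation}\label{adef}
 a(t):=\frac1{16\tau}\int_0^\tau J_s^2\dd s\sim\frac\Lambda\tau,\qquad\int_0^\tau J_s^2\ln\frac\Lambda s\dd s=o(\Lambda),\qquad\int_0^\tau sJ_s^2\dd s\le C\bar\eps^2|\ln\bar\eps|\tau^2 .
\end{equation}
The second relation uses $\int_0^\infty(1+\zeta)^{-2}\ln\zeta\dd\zeta=0$.

\emph{Step 2: Gaussian averages.} Let $\chi$ be a smooth cut-off function with $\chi=1$ in $[0,R^2/4]$ and $\chi=0$ in $[R^2/2,\infty)$. Then
\[
 (\chi J)_t=4\big(s(\chi J)_s\big)_s-\Sigma,\qquad\text{where }|\Sigma-\chi J_s^2|\le C\big(s(1+L)+s^{2-q}\big).
\]
By \eqref{negl} and \eqref{f1},
\begin{equation}\label{rem}
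 \int_0^\infty\big|\Sigma-\mathbf 1_{(0,\tau)}J_s^2\big|\Big(1+\Big|\ln\frac s\tau\Big|\Big)\ue^{-s/(8\tau)}\dd s\le C\bar\eps^2\tau .
\end{equation}
For $\rho>0$ let
\[
 B(\rho,t):=\int_0^\infty\chi J\,\frac{\ue^{-s/(4\rho)}}{4\rho}\dd s,\qquad D(\rho,t):=\int_0^\infty\Sigma\,\frac{\ue^{-s/(4\rho)}}{4\rho}\dd s .
\]
Integration by parts gives
\begin{equation}\label{transp}
 B_t=B_\rho-D,\qquad B(0^+,t)=0 .
\end{equation}
By \eqref{adef} and \eqref{rem}, we have $|D_{\rho\rho}|\le C\Lambda\rho^{-3}$ for $\rho\le\tau$. For $\rho/\tau$ in compact subsets of $(0,1]$, the same estimates give
\begin{equation}\label{Dexp}
 \partial_\rho^iD=4a\tau\,\partial_\rho^i(\rho^{-1})+O\big(\bar\eps^2|\ln\bar\eps|\,\tau^{-i}\big),\qquad i=0,1,2.
\end{equation}
Also $\int_0^\tau\rho^{-1}\ue^{-s/(4\rho)}\dd\rho=\int_{s/(4\tau)}^\infty z^{-1}\ue^{-z}\dd z=\ln\frac{4\tau}s-\gamma+O(\frac s\tau)$ for $s\le\tau$, so that
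\begin{equation}\label{Dint}
 \int_0^\tau D\dd\rho=4a\tau\Big(\ln\frac{4\tau}\Lambda-\gamma+o(1)\Big).
\end{equation}

Now define
\[
 b(t):=B(\tau,t),\qquad\eps(t):=-\tfrac14B_\rho(\tau,t),\qquad I(t):=\int_0^\tau B(\rho,t)\dd\rho .
\]
By \eqref{f1}, $\eps\sim\bar\eps$ and $b\to0$. Let $\ell:=\ln\frac1\eps$, so that $a\sim\eps/\ell$. From \eqref{transp}--\eqref{Dint} we get
\begin{equation}\label{odes}
 b'\sim-4a,\qquad\tau\eps'=-a+O(\eps^2\ell),\qquad I'=-4a\tau\,(x+o(1)),
\end{equation}
where $x:=\ell+\ln\ell+\ln4-\gamma$. Slow variation then gives $b\sim4a\tau$.

\emph{Step 3: a relation between $I$ and $\eps$.} Integrating by parts twice, we have
\[
 I=\tau b+2\eps\tau^2+\frac12\int_0^\tau\rho^2B_{\rho\rho}\dd\rho .
\]
Fix a late time $t_0<T$. By \eqref{transp},
\[
 B_{\rho\rho}(\rho,t)=B_{\rho\rho}(\rho+t-t_0,t_0)-\int_0^{t-t_0}D_{\rho\rho}(\rho+t',t-t')\dd t',
\]
and the first term stays bounded as $t\nearrow T$. Substitute $\rho=\tau z$ and $t'=\tau y$. By \eqref{Dexp} and slow variation, $\tau^3D_{\rho\rho}/\Lambda(t)$ converges to $8(1+y)(z+y)^{-3}$, and it is dominated by $C(1+y)^{3/2}(z+y)^{-3}$. Hence
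\[
 \frac12\int_0^\tau\rho^2B_{\rho\rho}\dd\rho\sim-4\Lambda\tau\int_0^1z^2\int_0^\infty\frac{1+y}{(z+y)^3}\dd y\dd z=-3\Lambda\tau .
\]
We conclude that $\varrho:=I/\tau^2-2\eps\sim a$.

\emph{Step 4: integration.} Let a dot denote $\tau\frac{\mathrm d}{\mathrm dt}$, the derivative with respect to $|\ln\tau|$. By \eqref{odes},
\[
 \dot\ell=\frac a\eps\big(1+O(\eps\ell^2)\big),\qquad\dot\varrho=\frac{I'}\tau+\frac{2I}{\tau^2}-2\dot\eps=4\eps-4a\,(x-1+o(1)).
\]
Since $\dot\varrho/\eps=(\varrho/\eps)^{\textstyle\cdot}-\dot\ell\varrho/\eps$ and $\varrho/\eps\to0$, this means
\[
 \dot\ell\,(x-1+o(1))=1-\Big(\frac\varrho{4\eps}\Big)^{\textstyle\cdot}.
\]
Integration gives $\frac12\ell^2+\ell(\ln\ell+\ln4-\gamma-2)+o(\ell)=|\ln\tau|$. Equivalently, $\frac12(x-2)^2=|\ln\tau|+o(\ell)$. Thus $x=2+\sqrt{2|\ln\tau|}+o(1)$. As $\Lambda/\tau\sim\eps/\ell=4\ure^{-\gamma-x}$, we arrive at \eqref{free}.
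\end{proof}

\subsection{Conclusion. Proof of Theorem~\ref{th:class}}
\begin{proof}[Proof of Theorem~\ref{th:class}]
Choose $M\ge T+1$ such that \eqref{adm} holds. The weak convergence was shown in Lemma~\ref{lm:mass}. If $\Theta$ is bounded, Lemma~\ref{lm:marg} applies; otherwise Lemma~\ref{lm:free} does. The two laws exclude each other, since \eqref{profile} forces $\Lambda\sim8/\|u(\cdot,t)\|_\Linf$.
\end{proof}

The proof also shows that $\Bf$ consists precisely of the data for which $T<\infty$ and $\Theta$ is unbounded.

\section{Notes on stability and on the threshold of blow-up}\label{sec:notes}
We first exhibit data which produce a good record. For small $Z>0$ let
\[
 \eps:=\frac1{|\ln Z|},\qquad\ell:=\ln\frac1\eps,\qquad\Lambda:=\frac{\eps Z}\ell,\qquad
 c_Z(x):=\frac{8\Lambda}{(\Lambda+|x|^2)^2}+\frac{4\eps\Lambda^2}{(\Lambda+|x|^2)^3}.
\]
The transform $J$ of $c_Z$ is $\Phi_\Lambda-\eps\phi_\Lambda$. Moreover, $\int_\Omega c_Z<2\pi(4+\eps)$, and $|x|^2c_Z$ is bounded independently of $Z$.

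\begin{lemma}\label{lm:data}
Let $Z$ be small, depending on $M$. If $u_0$ satisfies \eqref{adm}, $u_0\le M/\Lambda$, and $u_0=c_Z$ for $|x|^2\le R^2/2$, then $u_0\in\Bf$ and $T\le2Z$.
\end{lemma}
\begin{proof}
Put $c_1:=8\cdot21^{q/\theta}$, and fix $\xi>0$ with $2c_1\xi\le\min\{\delta_0,1\}$. Let $S:=Z\eps^{-2q/\theta}$, so that $\eps^2S\ge Z$. All limits below refer to $Z\to0$. Note that $\Phi_\Lambda(yZ)\sim4\eps Z$ for fixed $y>0$.

Let $e_-:=\eps+C_1\eps^2$. As $\cN[\Phi_\Lambda-e_-s]\ge-4e_--e_-^2$ and $F\ge-CS\ge-\eps^2$, the function
\[
 \psi_-:=\Phi_\Lambda(s)-e_-s-(4e_-+e_-^2+\eps^2)t
\]
is a subsolution for $s\le S$ and $t\le Z$. It lies below $J$ at $t=0$ and at $s=0$. If $C_1$ is large, it also does so at $s=S$, because $J_t\ge-C$. So $J\ge\psi_-$. Together with the monotonicity of $J/s$, this gives, for $t\le Z$ with $t<T$,
\begin{equation}\label{lower}
 J(yZ,t)\ge\eps\big(4(Z-t)-yZ\big)-o(\eps Z)\ \text{ for fixed }y>0,\qquad J(s,t)\ge-7\eps s\ \text{ for }s\le S .
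\end{equation}

In particular, $J(\xi Z,t)\ge2\eps\xi Z$ for $t\le(1-\xi)Z$. We apply Lemma~\ref{lm:low} with radius $\xi Z$, with $\sigma=\eps$, and with $\eps^4Z$ in place of $\Lambda$. The waiting time is $o(\Lambda)$ and is therefore covered by \eqref{short}. Hence $T>(1-\xi)Z$, and $L\le C(\eps^4Z)^{1-q}$ up to time $(1-\xi)Z$. As $q<2$, it follows that $F\le\eps^2$ for $s\le S$.

Therefore, with $e_+:=\eps-4\Lambda/Z-C_1\eps^2\sim\eps$, the function
\[
 \psi_+:=\Phi_\Lambda(Z)+\eps\Lambda-e_+(s+4t)+\eps^2t
\]
is a supersolution in $[0,S]\times[0,(1-\xi)Z]$, and it is positive at $s=0$. The inequalities $\Phi_\Lambda(s)\le\Phi_\Lambda(Z)+4\Lambda s/Z$ and $\phi_\Lambda\ge s-\Lambda$ give $J\le\psi_+-C_1\eps^2s$ at $t=0$. If $C_1$ is large, then \eqref{basic} gives $J\le\psi_+$ at $s=S$. We conclude that $J(8\xi Z,(1-\xi)Z)\le-(4\xi-o(1))\eps Z$. So $\Theta$ exceeds
\[
 A:=\frac\eps{3\,\omega(8\xi Z)}
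\]
at time $(1-\xi)Z$. Observe that $A\to\infty$.

Suppose that $-J(s,t)\ge As\omega(s)$ for some $s>0$ and $t\le(1-\xi)Z$. Then $s\le S$, because $A\omega(S)\ge1/(3\eps)$ by \eqref{om}, whereas $-J/s\le C$. So \eqref{lower} gives $A\omega(s)\le7\eps$, and hence $s\le c_1\xi Z\le Z$ by \eqref{om}. For $t\le Z/2$, however, $J>0$ in $(0,Z]$ by \eqref{lower} and concavity. Thus $t>Z/2$ and $s\le\delta_0t$. The first record at level $A$ is therefore $\delta_0$-good, and Lemma~\ref{lm:trap} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exist}]
Let $u_0\in\Bf$. Choose $M\ge T+1$ such that \eqref{adm} holds in a neighbourhood of $u_0$, and let $0<\eta<\min\{T/2,1\}$. By Lemma~\ref{lm:mass}, there are $S>0$ and $t_1\in(T-\eta,T)$ with $-J(S,t)/S<\delta_0$ for $t\in[t_1,T)$.

Take $A>\max\{1/\delta_0,\max_{[0,t_1]}\Theta\}$ so large that every record at level $A$ has $Z\le\min\{S,\delta_0T/2,\eta\}$. Then take $t_2\in(t_1,T)$ with $\Theta(t_2)>A$. By Lemma~\ref{lm:loc}, the strict inequalities persist up to time $t_2$ for all data near $u_0$. Each of these solutions therefore has a $\delta_0$-good record at some time in $(t_1,t_2)$. By Lemma~\ref{lm:trap}, it undergoes free collapse at a time in $(T-\eta,T+\eta)$. This proves the first assertion.

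Now let $m_0>8\pi$. Fix $\rho_0\in X$ with $\int_\Omega\rho_0=1$ and $\rho_0=0$ for $|x|^2\le S_1:=R^2/2$. For small $Z$, the functions
\[
 u_0^\beta:=\beta c_Z+\Big(m_0-\beta\int_\Omega c_Z\Big)\rho_0,\qquad\beta\in[0,1],
\]
belong to $X$ and have mass $m_0$. They satisfy \eqref{adm} with $M$ independent of $Z$ and $\beta$, as well as $J(S_1,0)\ge-\eps S_1$.

Suppose that one of these solutions blows up at a small time $T$. By Lemma~\ref{lm:mass} and $J_t\ge-C$, we have $J(s,t)\le C(T-t)$ for all $s$. At $s=C(T-t)$ this gives $w(s,t)\ge3$, so $L(t)\ge c(T-t)^{1-q}$ by \eqref{basic}. Using \eqref{basic} once more, we find
\[
 0\ge J(S_1,T)\ge-\eps S_1-CT+cS_1T^{2-q}.
\]
Since $2-q<1$, we can fix $t_1>0$ with $Ct_1<4S_1$ such that, for all small $Z$, this inequality fails for $T=t_1$. Thus $T(u_0^\beta)\ne t_1$ for every $\beta$.

For $\beta=0$ we have $J(S_1,t)\ge4S_1-Ct>0$ for $t\le t_1$, so $T(u_0^0)>t_1$ by Lemma~\ref{lm:mass}. For $\beta=1$, Lemma~\ref{lm:data} gives $u_0^1\in\Bf$ and $T(u_0^1)<t_1$. The sets
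\[
 \{\beta:\ T(u_0^\beta)>t_1\}\qquad\text{and}\qquad\{\beta:\ u_0^\beta\in\Bf,\ T(u_0^\beta)<t_1\}
\]
are therefore nonempty, disjoint and relatively open in $[0,1]$. Some $\beta$ belongs to neither. For this $\beta$ we have $T(u_0^\beta)<t_1$ and $u_0^\beta\notin\Bf$, so $u_0^\beta\in\Bm$ by Theorem~\ref{th:class}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:threshold}]
As $q>1$, the function $\mu^{-1/(p-1)}$ is integrable over $\Omega$. H\"older's inequality and $\kappa\le0$ give $m'\le-cm^p$, with $c$ independent of $u_0$. By Theorem~\ref{th:class}, blow-up requires $\lim_{t\nearrow T}m(t)\ge8\pi$. So all data of mass at most $8\pi$ belong to $\mathcal G$.

Moreover, there is $t_*>0$, independent of $u_0$, such that $m(t)<4\pi$ for all $t\in[t_*,T)$. Hence $\mathcal G=\{T>t_*\}$, and this set is open by Lemma~\ref{lm:loc}. Thus $\mathcal G$ and $\Bf$ are disjoint open sets whose union has complement $\Bm$, which implies the remaining assertions.
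\end{proof}

\end{document}
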